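# Moment cones, Levi subgroups, and Horn's recursion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berenstein and Sjamaar described the moment cone of a pair of compact Lie groups by inequalities indexed by Schubert calculus. We show that, for every pair, the minimal list of inequalities can be generated by induction on Levi subgroups, without cohomology. We also characterize Levi-movability, for every pair and every parabolic, by counts of roots. From this we deduce the analogue of Horn's conjecture for the diagonal embeddings of all orthogonal and symplectic groups. An example shows that this analogue is false for general pairs.

## 1. Introduction

Let $\tilde K$ be a closed connected subgroup of a compact connected Lie group $K$. The projections of coadjoint orbits of $K$ to $\tilde{\mathfrak k}^*$ are governed by a polyhedral cone $\Delta$, the moment cone of $T^*K$. Berenstein and Sjamaar [BS] found a complete set of inequalities for $\Delta$, indexed by nonzero intersection numbers of Schubert classes. Belkale and Kumar [BK1] showed, for diagonal embeddings, that only the *Levi-movable* intersections are needed. Ressayre [R1] proved for general pairs that the Levi-movable intersections of multiplicity one give a minimal list.

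All these lists are found by computing in cohomology. For the diagonal embedding of $\mathrm U(n)$ there is another answer, conjectured by Horn [H] and proved by Klyachko [Kly] and Knutson and Tao [KT]: an inequality is listed when a certain weight lies in the cone of a smaller unitary group. This suggests two problems.

(i) Generate the inequalities of $\Delta$ from the cones of smaller pairs.

(ii) Decide Levi-movability from data attached to a Levi subgroup.

The earlier results closest to ours concern diagonal embeddings. For (ii), Belkale and Kumar [BK1] gave two kinds of necessary conditions, "character" and "dimension" inequalities. Purbhoo and Sottile [PS] gave a necessary and sufficient system for cominuscule flag varieties. Both problems were solved in types B and C by reduction to Grassmannians and Lagrangian Grassmannians [BK2, R2]. These reductions do not cover type D. For linear representations, Vergne and Walter [VW] introduced a necessary Horn condition, and with Baldoni [BVW] they showed that it determines the cone for quivers.

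We prove three theorems.

* Theorem 3.1.1 solves (i) for every pair, and produces the minimal list.
* Theorem 3.2.1 solves (ii) for every pair and every parabolic. It extends the criterion of [PS], with different inequalities.
* Theorem 3.3.1 shows that for diagonal embeddings of orthogonal and symplectic groups the character inequalities, imposed in each degree, are sufficient. This gives a recursion of exactly Horn's kind, including type D.

One would like the third theorem to hold for every pair. Section 6.2 shows that it does not: Horn's rule can produce a false inequality. We do not settle it for the diagonal embeddings of exceptional groups, to which the first two theorems do apply.

The proof of the first theorem is short. It combines an index count going back to Horn [H] with the description of faces due to Brion [Br] and Ressayre [R1]. The main new step in the other two is to study a general *pair* of points in an excess intersection. This is modelled on Schofield's study of a general homomorphism of quiver representations [Sc], and on Belkale's proof of Horn's conjecture [Be]. Our comparison of symmetric and exterior squares is in the spirit of [BK2].

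Section 2 contains preliminaries. The results are stated in Section 3 and proved in Sections 4 and 5. Section 6 contains examples, and the appendix collects some linear algebra.

## 2. Subgroups and Schubert cells

### 2.1. The cone

Let $\tilde G\subset G$ be the complexifications, with maximal tori $\tilde T\subset T$. Put $\hat G=\tilde G\times G$ and embed $\tilde G$ diagonally. Objects attached to $\tilde G$ carry a tilde and those attached to $\hat G$ a hat. Thus $\hat R_+$ is a set of positive roots, $\hat W$ is the Weyl group, and $\hat{\mathfrak t}^*_+$ is the real dominant chamber.

The cone $\Delta$ consists of the $\lambda\in\hat{\mathfrak t}^*_+$ whose coadjoint $\hat K$-orbit contains an element vanishing on $\tilde{\mathfrak k}$. It is a rational convex polyhedral cone. A dominant weight $\lambda$ lies in it if and only if some irreducible module $V_{n\lambda}$, $n>0$, has a nonzero $\tilde G$-invariant vector [BS].

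Call the pair *effective* if $\tilde{\mathfrak g}$ contains no nonzero ideal of $\mathfrak g$, or equivalently if $\tilde{\mathfrak t}$ acts faithfully on $\mathfrak g/\tilde{\mathfrak g}$. A common ideal $\mathfrak a$ splits off both Lie algebras. Then $\Delta$ is the product of the cone of the quotient pair and the set of pairs of dual dominant weights of $\mathfrak a$. So nothing is lost in assuming the pair effective.

**2.1.1. Lemma** (cf. [R1]). *The codimension of $\Delta$ is the dimension of the kernel of the action of $\tilde{\mathfrak t}$ on $\mathfrak g/\tilde{\mathfrak g}$.*

*Proof.* The cone projects onto the chambers of both factors, so by convexity it contains regular points. By the principal cross-section theorem [LMTW], its codimension is then the dimension of the principal stabilizer of $\hat K$ on $T^*K$. This is the principal stabilizer of $\tilde K$ on $\mathfrak k^*=\tilde{\mathfrak k}^*\oplus(\mathfrak k/\tilde{\mathfrak k})^*$, which is the stated kernel. ∎

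### 2.2. Schubert data

Let $X$ be the full flag variety of $\hat G$. For $w\in\hat W$ put $R(w)=w^{-1}\hat R_+$, and let $x_w\in X$ be the $\hat T$-fixed point with tangent weights $R(w)$. The line bundle $\mathcal L_\lambda$ with sections $V_\lambda$ has weight $w^{-1}\lambda$ at $x_w$.

Let $\chi$ be a cocharacter of $\tilde T$. Subscripts such as $U_j$ and $U_{<0}$ denote sums of weight spaces of $\chi$. Let $\hat P$ and $\tilde P$ be the parabolics with Lie algebras $\hat{\mathfrak g}_{\ge0}$ and $\tilde{\mathfrak g}_{\geq 0}$. Let $\hat L=\tilde L\times L$ be the centralizer of $\chi$, with Weyl group $\hat W_\chi$. We call $(\tilde L,L)$ the *Levi pair*. Let $\Delta_\chi\subset\hat{\mathfrak t}^*$ be the union of the $\hat W_\chi$-translates of its moment cone.

A *datum* is a pair $(\chi,w)$. It determines the flag variety $C=\hat Lx_w$ of $\hat L$ and the Schubert cell $C^+=\hat Px_w$. It also determines the maps
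$$\pi\colon C^+\to C,\quad \pi(z)=\lim_{t\to0}\chi(t)z,\qquad\qquad m\colon Y=\tilde G\times^{\tilde P}C^+\to X,$$
and the inequality
$$\langle w^{-1}\lambda,\chi\rangle\ge0. \tag{2.1}$$
Put
$$n_j(w)=\#\{\alpha\in R(w)\mid\alpha(\chi)=j\},\qquad \tilde n_j=\#\{\alpha\in\tilde R\mid \alpha(\chi)=j\}.$$

**2.2.1. Definition.** The datum is

* *balanced* if $\sum_{j<0}n_j(w)=\sum_{j<0}\tilde n_j$, that is, $\dim Y=\dim X$;
* *covering* if $m$ is dominant;
* *Levi-movable* if the action map $\tilde{\mathfrak g}_{<0}\to(T_xX)_{<0}$ is bijective for general $x\in C$.

A Levi-movable datum is balanced, and it is covering because $dm$ is surjective at $[1,x]$.

A fibre of $m$ is the intersection of a Schubert cell of $\tilde G/\tilde P$ with the preimage of a Schubert cell of $G/P$. So "balanced and covering" is the nonvanishing condition of Berenstein and Sjamaar, and their theorem reads as follows.

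**2.2.2. Theorem** ([BS, Theorem 3.3.1]). *The cone $\Delta$ is cut out of $\hat{\mathfrak t}^*_+$ by the inequalities (2.1) of finitely many balanced covering data with $\chi$ dominant.*

## 3. Main results

### 3.1. The facets of the moment cone

Call $\chi$ *admissible* if it is dominant and primitive and its annihilator in $\tilde{\mathfrak t}^*$ is spanned by weights of $\mathfrak g/\tilde{\mathfrak g}$. There are finitely many such $\chi$. The spanning condition says that the Levi pair becomes effective after division by the image of $\chi$.

**3.1.1. Theorem.** *Let the pair be effective. Consider the admissible $\chi$ and the cosets $w\hat W_\chi$ such that*

(i) *$(\chi,w)$ is balanced;*

(ii) *$w^{-1}\lambda\in\Delta_\chi$ for some regular dominant $\lambda$.*

*Their inequalities (2.1) define exactly those facets of $\Delta$ that are not contained in a wall of the chamber, each facet once. All these data are Levi-movable.*

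Condition (i) is a count of roots. Condition (ii) asks whether a system of linear inequalities has a solution, and the theorem itself supplies that system when it is applied to a smaller effective pair. So the recursion is closed and uses no cohomology. Since the facets of a cone are unique, it generates Ressayre's list.

### 3.2. Levi-movability

Let $\eta$ be a second cocharacter of $\tilde T$, and let $u\in w\hat W_\chi$. Then $x_u\in C$, so $\eta$ and $x_u$ form a datum for the Levi pair. We denote it by $(\eta,u)$.

**3.2.1. Theorem.** *A datum $(\chi,w)$ is Levi-movable if and only if*

(a) *$n_j(w)=\tilde n_j$ for all $j<0$;*

(b) *for all $\eta\in\tilde W\chi$ and $u\in w\hat W_\chi$ such that $(\eta,u)$ is balanced and covering for the Levi pair,*
$$\#\{\alpha\in R(u)\mid\alpha(\chi)<0,\ \alpha(\eta)<0\}\ \le\ \#\{\alpha\in\tilde R\mid\alpha(\chi)<0,\ \alpha(\eta)<0\}.$$

The data in (b) need not be Levi-movable, so in general this reduces the question to the Schubert calculus of the Levi pair. In the following case it is a closed recursion.

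**3.2.2. Corollary.** *Suppose the weights of $\chi$ on $\tilde{\mathfrak g}$ lie in $\{-1,0,1\}$. Then $(\chi,w)$ is balanced and covering if and only if (a) and (b) hold. Every $\eta$ in (b) satisfies the same hypothesis for the Levi pair.*

### 3.3. Horn's conjecture for the classical groups

For $j<0$ define
$$\theta_j=\sum_{\alpha\in R(w),\ \alpha(\chi)=j}\alpha\ -\sum_{\alpha\in\tilde R,\ \alpha(\chi)=j}(\alpha,0)\ \in\ \hat{\mathfrak t}^*.$$
This is the weight at $x_w$ of the globally generated line bundle $\mathcal D_j=\det(TX|_C)_j\otimes\det\tilde{\mathfrak g}_j^*$ on $C$. *Horn's condition* is
$$\theta_j\in\Delta_\chi\quad\text{for all }j<0. \tag{H}$$
Pairing with $\chi$ shows that (H) implies (a).

As observed in [BK1], Levi-movability implies (H), because the determinant of $\tilde{\mathfrak g}_j\to(T_xX)_j$ is then a nonzero $\tilde L$-invariant section of $\mathcal D_j$. For the diagonal embedding of $\mathrm U(n)$, (H) is the condition in Horn's conjecture.

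**3.3.1. Theorem.** *Let $\tilde G$ be $\mathrm{SO}(E)$ or $\mathrm{Sp}(E)$, embedded diagonally in $G=\tilde G^{s-1}$, where $s\ge3$. Write $E=S\oplus B\oplus S^*$, where $S$ and $S^*$ are isotropic and $B$ is their orthogonal complement. Let $\chi$ act on these summands with weights $1,0,-1$. Then $(\chi,w)$ is Levi-movable if and only if (H) holds.*

When $\tilde G$ is semisimple, the admissible cocharacters span the rays of the chamber, so they are proportional to cocharacters of this form. Theorems 3.1.1 and 3.3.1 therefore give the following.

**3.3.2. Corollary.** *For a semisimple orthogonal or symplectic group, $\Delta$ is cut out of the chamber by the inequalities (2.1) of the data in Theorem 3.3.1 that satisfy (H).*

Here (H) consists of two membership tests in the cone of $\mathrm{GL}(S)$ and one in the cone of $\mathrm{SO}(B)$ or $\mathrm{Sp}(B)$.

## 4. Faces and fibres

### 4.1. Proof of Theorem 3.1.1

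The following lemma is standard [Br, R1].

**4.1.1. Lemma.** *If $(\chi,w)$ is covering, then (2.1) holds on $\Delta$. The face on which it is an equality is $\{\lambda\in\hat{\mathfrak t}^*_+\mid w^{-1}\lambda\in\Delta_\chi\}$.*

*Proof.* Let $\sigma$ be a nonzero invariant section of $\mathcal L_\lambda$. It is nonzero at some $z\in C^+$. The order of $\sigma(\chi(t)z)=\chi(t)\sigma(z)$ at $t=0$ is $\langle w^{-1}\lambda,\chi\rangle$, so this number is nonnegative. If it is zero, then $\sigma|_C\ne0$, and $w^{-1}\lambda\in\Delta_\chi$ by the Borel–Weil theorem for $\hat L$. Both conclusions extend to real $\lambda$ by rationality of the cones.

Conversely, suppose that a point of the $(\hat K\cap\hat L)$-orbit of $w^{-1}\lambda$ vanishes on $\tilde{\mathfrak k}\cap\tilde{\mathfrak l}$. This point is fixed by $\chi$, so it vanishes on $\tilde{\mathfrak k}$. Hence $\lambda\in\Delta$, and (2.1) is an equality. ∎

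Suppose that (i) and (ii) hold. Identify $X$ with the Kähler coadjoint orbit of the regular weight $\lambda$ in (ii). As just seen, $C$ contains a zero $x$ of the moment map of $\tilde K$. The orbit $\tilde Kx$ is isotropic, so the stabilizer of $x$ in $\tilde{\mathfrak g}$ is the complexification of its stabilizer in $\tilde{\mathfrak k}$. The latter lies in the Lie algebra of a torus, because $\lambda$ is regular.

Hence the stabilizer meets $\tilde{\mathfrak g}_{<0}$ trivially, and $\tilde{\mathfrak g}_{<0}\to(T_xX)_{<0}$ is injective. By (i) it is bijective. So the datum is Levi-movable, and Lemma 4.1.1 applies.

The chamber $w^{-1}\hat{\mathfrak t}^*_+$ lies in one chamber of $\hat L$, within which $\Delta_\chi$ is convex. By (ii), $\Delta_\chi$ meets its interior. So the face in Lemma 4.1.1 has the same dimension as $\Delta_\chi$. By Lemma 2.1.1, applied to both pairs, $\Delta$ has full dimension and this face is a facet exactly when $\chi$ satisfies the spanning condition. The face contains $\lambda$, so it does not lie in a wall.

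Conversely, take a facet that does not lie in a wall. By Theorem 2.2.2 it is defined by a balanced covering datum with $\chi$ dominant, and we may take $\chi$ primitive. The facet contains a regular point, so Lemma 4.1.1 gives (ii). By the preceding paragraph $\chi$ is admissible.

Finally, the facet determines the ray through $w\chi$. This ray determines the dominant primitive $\chi$ and the coset $w\hat W_\chi$. ∎

### 4.2. Two points in a fibre

Let $\eta$ be a cocharacter of $\tilde T$. Let $\hat Q\subset\hat L$ and $\tilde Q\subset\tilde L$ be its parabolics. The $\hat Q$-orbits in $C$ are the cells $\hat Qx_u$ with $u\in w\hat W_\chi$. Call such a cell $Z$ *covering* if $\tilde LZ$ is dense in $C$. This means that $(\eta,u)$ is covering for the Levi pair.

Put $d_\eta=\dim\tilde{\mathfrak g}_{\chi<0,\eta\ge0}$. For $z\in C^+$ let $r_\eta(z)$ be the rank of the action map
$$\hat{\mathfrak g}_{\chi<0,\eta\ge0}\longrightarrow T_zX/T_zC^+ .$$
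The function $r_\eta$ is lower semicontinuous. It is constant on $\hat Q$-orbits, because $\hat Q$ preserves $C^+$ and normalizes the source. In particular it is constant on $\chi$-orbits, so $r_\eta(\pi(z))\le r_\eta(z)$. Moreover
$$r_\eta(x_u)=\#\{\alpha\in R(u)\mid\alpha(\chi)<0\le\alpha(\eta)\}.$$
When (a) holds, the inequality in (b) therefore says that $r_\eta(x_u)\ge d_\eta$.

**4.2.1. Proposition.** *Let $k$ be the dimension of a general nonempty fibre of $m$. Then there are $\eta\in\tilde W\chi$ and a covering cell on which $r_\eta\le d_\eta-k$.*

*Proof.* Regard $Y$ as the set of pairs $(q,z)\in\tilde G/\tilde P\times X$ with $z\in qC^+$. Choose a dense $\tilde G$-stable open set $Y^\circ$ that $m$ maps smoothly, with relative dimension $k$, to the smooth locus of $\overline{m(Y)}$. Let $\mathcal S$ be an irreducible component of $Y^\circ\times_XY^\circ$. It is smooth and $\tilde G$-stable, has dimension $\dim Y+k$, and dominates $Y$ under the first projection.

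By the Bruhat decomposition, a dense open subset of $\mathcal S$ lies over a single $\tilde G$-orbit in $(\tilde G/\tilde P)^2$. Let this be the orbit of $(\tilde P,v\tilde P)$, where $v$ normalizes $\tilde T$. Put $\eta=v\chi$ and $P'=v\tilde Pv^{-1}$. The open subset has the form $\tilde G\times^{\tilde P\cap P'}N$, where $N$ is a smooth subvariety of $C^+\cap vC^+$. Since it dominates $Y$, the set $\tilde PN$ is dense in $C^+$.

We have
$$\dim\tilde P/(\tilde P\cap P')=\dim P'/(\tilde P\cap P')=d_\eta .$$
Comparing $\dim\mathcal S$ with $\dim Y$ now gives
$$\dim C^+-\dim N=d_\eta-k .$$

Let $z\in N$. The space $T_z(vC^+)=\hat{\mathfrak g}_{\eta\ge0}z$ has dimension $\dim C^+$, and its intersection with $T_zC^+$ contains $T_zN$. So its image in $T_zX/T_zC^+$ has dimension at most $d_\eta-k$. Hence
$$r_\eta(\pi(z))\le r_\eta(z)\le d_\eta-k.$$

Finally, $\tilde L\pi(N)=\pi(\tilde PN)$ is dense in $C$. So one of the finitely many cells that meet $\pi(N)$ is covering. ∎

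### 4.3. Proof of Theorem 3.2.1 and Corollary 3.2.2

Suppose that $(\chi,w)$ is Levi-movable. Then (a) is clear. The points of $C$ at which the action map is bijective form a nonempty $\tilde L$-stable open set, which meets every covering cell. At such a point $\tilde{\mathfrak g}_{\chi<0,\eta\ge0}$ injects into the normal space, so $r_\eta\ge d_\eta$. This is (b).

Conversely, assume (a) and (b). We first show that the datum is covering. If it is not, then $k>0$, because $\dim Y=\dim X$. Proposition 4.2.1 gives a covering cell on which $r_\eta<d_\eta$. Let $Z$ be a covering cell of least dimension in its closure. By semicontinuity, $r_\eta<d_\eta$ on $Z$.

We claim that $Z$ is balanced. For general $x\in C$, minimality gives $x\notin\tilde L(\bar Z\setminus Z)$. So the set $\{q\in\tilde L/\tilde Q\mid x\in qZ\}$ is nonempty and projective. The condition imposed by the first factor of $\hat L=\tilde L\times L$ confines this set to a Schubert cell, which is affine. Hence the set is finite, and $Z$ is balanced. This contradicts (b).

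So the datum is covering. The determinant of $\tilde{\mathfrak g}/\tilde{\mathfrak p}\to T_zX/T_zC^+$ is therefore nonzero at some $z\in C^+$. This determinant is a $\chi$-invariant section of a line bundle on $C^+$. By (a), $\chi$ acts trivially on the fibres of this bundle over $C$. As in Lemma 4.1.1, the section is then nonzero at $\pi(z)$, which proves Levi-movability. (This last step is the numerical criterion of [BK1, RR].) ∎

For the corollary, let $(\chi,w)$ be balanced and covering. At a general $z\in C^+$ the space $\tilde{\mathfrak g}_{-1}$ surjects onto the normal space, so $\hat{\mathfrak g}_{\ge-1}z=T_zX$. This property is $\hat P$-invariant, so it holds at $x_w$. Thus $n_j(w)=0$ for $j<-1$, and (a) follows. By the preceding paragraph the datum is Levi-movable. The last assertion holds because $\eta$ is conjugate to $\chi$. ∎

## 5. The classical groups

We use the marked and filtered spaces of the appendix, with their cohomology $H^0,H^1$ and Euler characteristic $e$.

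### 5.1. Translation into linear algebra

For any diagonal embedding, a point $x\in C$ is an $s$-tuple of $\chi$-stable Borel subalgebras $\mathfrak b_i\subset\tilde{\mathfrak g}$. Mark each subspace $U\subset\tilde{\mathfrak g}$ by the spaces $U\cap\mathfrak b_i$. The action map in degree $j$ is then the map $\tilde{\mathfrak g}_j\to\bigoplus_i\tilde{\mathfrak g}_j/(\tilde{\mathfrak g}_j\cap\mathfrak b_i)$.

So Levi-movability means that $\tilde{\mathfrak g}_{<0}$ is acyclic for general $x$, and (a) means that $e(\tilde{\mathfrak g}_j)=0$ for $j<0$. Also $d_\eta-r_\eta(x)=e(\tilde{\mathfrak g}_{\chi<0,\eta\ge0})$. Theorem 3.2.1 therefore gives the following.

**5.1.1. Lemma.** *For a diagonal embedding, suppose that (a) holds but the datum is not Levi-movable. Then for general $x$ there is a cocharacter $\eta$ of $\tilde L$, conjugate to $\chi$ in $\tilde G$, with $e(\tilde{\mathfrak g}_{\chi<0,\eta\ge0})>0$.*

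If (H) holds, then a general $x$ is semistable for every $\mathcal D_j$. For any cocharacter $\eta$ of $\tilde L$, the weight of $\mathcal D_j$ at $\lim_{t\to0}\eta(t)x$ is then nonnegative. This says that
$$\sum_p p\;e(\operatorname{gr}_p\tilde{\mathfrak g}_j)\le0, \tag{5.1}$$
where $\operatorname{gr}$ refers to the filtration by the subspaces $\eta\ge p$.

Now take the setting of Theorem 3.3.1, and put $A=S^*$. Then
$$\tilde{\mathfrak g}_{-1}=\operatorname{Hom}(S,B)=A\otimes B,\qquad\tilde{\mathfrak g}_{-2}=\Sigma A.$$
Here $\Sigma=\Lambda^2$ in the orthogonal case and $\Sigma=\operatorname{Sym}^2$ in the symplectic case. Let $\Sigma'$ denote the other of these two functors.

Each $\mathfrak b_i$ is the stabilizer of a self-dual filtration of $E$ with distinct weights. Thus $S$, $A$ and $B$ are filtered spaces, and the markings above are the tensor markings. The weights are constant on $C$. For each $i$, the weights of $A$ are nonzero, and their absolute values differ from one another and from those of $B$.

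Let $a_i$ be the least absolute value of a weight of $A$ in the $i$th filtration. We coarsen the filtrations of $B$ by replacing every weight in $(-a_i,a_i)$ by $0$. They remain self-dual, and the marking of $A\otimes U$ is unchanged for every subquotient $U$ of $B$.

For a subspace $J\subset B$, let $\mathcal T_J\subset\operatorname{Hom}(J,B/J)$ be the tangent space to its $\tilde L$-orbit in the Grassmannian.

**5.1.2. Lemma.** *For general $x$ the following hold.*

(i) *$H^1(\operatorname{End}(U)/\mathfrak p)=0$, where $U=S$ or $A$ and $\mathfrak p$ is the stabilizer of any flag in $U$.*

(ii) *$H^1(\mathcal T_J)=0$ for every $J\subset B$.*

(iii) *$H^1(A)=0$ if $H^0(A)\neq0$, and $H^1(\mathfrak{gl}(A)q)=0$ for every $q\in H^0(\operatorname{Sym}^2A)$.*

*Proof.* In each case the space is the tangent space, at some point, to one of finitely many $\tilde L$-orbits $O$. The point lies on $s$ Schubert cells or linear subspaces $\Omega_i$, where $\Omega_i$ is determined by the $i$th filtration. The marking is by the subspaces $TO\cap T\Omega_i$.

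Stratify each $O\cap\Omega_i$ into smooth pieces. By Kleiman's theorem [Kle], general $\tilde L$-translates of these pieces meet transversally in $O$. Their tangent spaces lie in the marked subspaces. So the marked subspaces are transverse too, which means that $H^1=0$. ∎

### 5.2. Two lemmas

**5.2.1. Lemma.** *Let $U_1$ and $U_2$ be filtered spaces, and let $\mathfrak p\subset\operatorname{End}(U_1)$ be a subspace with $H^1(\operatorname{End}(U_1)/\mathfrak p)=0$. Let $U\subset\operatorname{Hom}(U_1,U_2)$ satisfy $U\circ\mathfrak p\subset U$. Then $e(\operatorname{Hom}(U_1,J))\ge e(U)$ for some $J\subset U_2$.*

*Proof.* We use induction on $\dim U_2$. If $H^0(U)=0$, take $J=0$.

Otherwise choose $0\ne\phi\in H^0(U)$, with image $J_1$, and put $U'=U+\operatorname{Hom}(U_1,J_1)$. Composition with $\phi$ is a surjective morphism $\operatorname{End}(U_1)/\mathfrak p\to U'/U$. So $H^1(U'/U)=0$, and $e(U')\ge e(U)$. Now apply the inductive hypothesis to
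$$U'/\operatorname{Hom}(U_1,J_1)\subset\operatorname{Hom}(U_1,U_2/J_1),$$
and use the additivity of $e$. ∎

**5.2.2. Lemma.** *In the orthogonal case, suppose that $x$ is general and $H^0(\Lambda^2A)=0$. Put $A_0=H^0(A)$ and $A_1=A/A_0$. Then $\dim A_0\le1$ and $H^0(A\otimes A_1)=0$. If $A_0\ne0$, then $A_0\otimes U\cong U$ as marked spaces for every subquotient $U$ of $B$.*

*Proof.* The bound on $\dim A_0$ holds because $\Lambda^2A_0\subset H^0(\Lambda^2A)$.

Let $0\neq q\in H^0(\operatorname{Sym}^2A)$, and let $A_q\subset A$ be its image. Then $\mathfrak{gl}(A)q=A_q\cdot A$. Apply (A3) to $A$ and to $A/A_q$, and use Lemma 5.1.2(iii). This gives
$$h^0(A_q)\ge e(A_q)=e(A_q\cdot A)-e(A_q\wedge A)\ge h^0(A_q\cdot A)\ge1 .$$
So $A_0$ is a line contained in $A_q$, and $h^0(A_q\cdot A)=1$. Hence $q\in\operatorname{Sym}^2A_0$. In all cases, therefore, $H^0(A\otimes A)=A_0\otimes A_0$.

If $A_0=0$ we are done. Otherwise the weights $a_i'$ of the line $A_0$ are positive, and $H^1(A)=0$. So $H^1(A\otimes A_0)=0$ by (A2). The exact sequence of $A\otimes A_0\subset A\otimes A$ now gives $H^0(A\otimes A_1)=0$.

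In particular $e(A_0\otimes A_1)\le0$, whereas $e(A_0^*\otimes A_1)\ge0$ by Lemma 5.1.2(i). The difference $e(A_0\otimes A_1)-e(A_0^*\otimes A_1)$ is the sum over $i$ of the number of weights of $A_1$ in $[-a_i',a_i')$. So there are no such weights, and $a_i'=a_i$. The last assertion follows because $B$ has no weight in $[-a_i,0)$. ∎

### 5.3. Proof of Theorem 3.3.1

Assume (H), and let $x$ be general. We must show that $\Sigma A$ and $A\otimes B$ are acyclic. Both have $e=0$.

*Step 1: $\Sigma A$ is acyclic.* Suppose not, and apply Lemma 5.1.1 to the isometry group of $S\oplus A$. There $\eta$ has weights $\pm1$ on $A$, so we obtain a quotient $Q=A/A'$ with $e(\Sigma Q)<0$. Choose $Q$ with $e(\Sigma Q)$ least, and then with $\dim Q$ least.

We claim that $H^0(A'\otimes Q)=0$. A nonzero element is a filtered map $A'^*\to Q$, with image $Q_1\neq0$. It induces a surjective morphism from $A'^*\otimes Q$ to the kernel of $\Sigma Q\to\Sigma(Q/Q_1)$. By Lemma 5.1.2(i) this kernel has $H^1=0$, and hence $e\ge0$. So $e(\Sigma(Q/Q_1))\le e(\Sigma Q)$, contrary to the choice of $Q$.

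Let $\eta$ have weight $0$ on $A'$ and weight $-1$ on a complement. For $j=-2$ the left side of (5.1) is
$$-2e(\Sigma Q)-e(A'\otimes Q)>0,$$
a contradiction.

*Step 2: a distinguished subspace of $B$.* Suppose from now on that $A\otimes B$ is not acyclic. Take $\eta$ from Lemma 5.1.1. By Step 1, $e(\tilde{\mathfrak g}_{-2,\eta\ge0})\le0$. So $U=\tilde{\mathfrak g}_{-1,\eta\ge0}$ has $e(U)>0$. This subspace of $\operatorname{Hom}(S,B)$ is stable under composition with the parabolic subalgebra $\operatorname{End}(S)_{\eta\geq0}$. By Lemma 5.2.1, there is $J\subset B$ with $e(A\otimes J)>0$.

Choose $J$ with $e(A\otimes J)$ greatest, and then with $\dim J$ least. Then
$$e(A\otimes J'')>0\quad\text{for every nonzero quotient }J''\text{ of }J, \tag{5.2}$$
while $e(A\otimes J')\le0$ for every subspace $J'$ of $B/J$. A nonzero filtered map $J\to B/J$ would give a bijective morphism $A\otimes J''\to A\otimes J'$, contrary to (A2). Hence
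$$H^0(\operatorname{Hom}(J,B/J))=0 .$$

*Step 3: $H^1(\operatorname{Hom}(J,B/J))\neq0$.* Let $B'$ be the space $B$ equipped with general filtrations that have the same weights but are not required to be self-dual.

We claim that $A\otimes B'$ is acyclic. Its marking is unchanged if we refine the filtrations of $B'$ and restore the original distinct weights. If it is not acyclic, apply Lemma 5.1.1 to $\mathrm{GL}(S\oplus B')$. Then apply Lemma 5.2.1 with $U_1=B'^*$ and $U_2=A$; its hypothesis holds as in Lemma 5.1.2(i). We obtain $A''\subset A$ with
$$e(A''\otimes B)=e(A''\otimes B')>0.$$
This contradicts (5.1) for $j=-1$, with $\eta$ of weight $1$ on $A''$ and weight $0$ on a complement. The claim follows.

Now suppose that $H^1(\operatorname{Hom}(J,B/J))=0$. Then the $s$ Schubert cells through $J$ in the ordinary Grassmannian of $B$ meet transversally at $J$. So their general translates meet. Thus $B'$ has a subspace with the same weights as $J$. This gives $H^0(A\otimes B')\ne0$, a contradiction.

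*Step 4: the radical.* Let $I=J\cap J^\perp$. An element $\phi\in\operatorname{Hom}(J,B/J)$ defines a bilinear form $\langle\phi\,\cdot,\cdot\rangle$ on $I$. It lies in $\mathcal T_J$ exactly when this form lies in $\Sigma I^*$.

Indeed, the condition is clearly necessary. If it holds, a lift $J\to B$ of $\phi$ can be corrected by an endomorphism of $J$ so that its form on all of $J$ has that symmetry. The corrected lift extends to an infinitesimal isometry of $B$.

Thus $\operatorname{Hom}(J,B/J)/\mathcal T_J=\Sigma'I^*$, and $\mathcal T_J$ surjects onto $\Sigma I^*$. Since $H^1(\mathcal T_J)=0$, Steps 2 and 3 give
$$e(\Sigma'I^*)<0,\qquad H^1(\Sigma I^*)=0. \tag{5.3}$$

In the symplectic case this is already impossible, because (A3) gives
$$e(\Lambda^2I^*)=h^0(\operatorname{Sym}^2I^*)-e(I^*)\ge h^0(I^*)-e(I^*)\ge0 .$$

*Step 5: the orthogonal case.* By (5.3) and (A3), $e(I^*)<0$.

We claim also that $H^0(J/I)=0$. Otherwise let $I_1/I$ be a line in $H^0(J/I)$. Its weights are nonnegative. The space $\mathcal T_J$ surjects onto the kernel $\mathcal T'$ of $I_1^*\otimes I^*\to\operatorname{Sym}^2I^*$, so $e(\mathcal T')\ge0$. On the other hand,
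$$e(\mathcal T')=e(\Lambda^2I^*)+e\bigl((I_1/I)^*\otimes I^*\bigr)\le e(\Lambda^2I^*)+e(I^*)=e(\operatorname{Sym}^2I^*)<0 .$$
This proves the claim.

Take $A_0$ and $A_1$ as in Lemma 5.2.2. A nonzero filtered map $J\to A_1$ would embed some $A\otimes J''$ in $A\otimes A_1$. This is impossible, because $H^0(A\otimes J'')\ne0$ by (5.2). Hence
$$H^0(A_1\otimes J^*)=0 .$$

The form on $B$ gives an injective filtered map $J/I\to J^*$. So $H^0(A_1\otimes J/I)=0$. By Lemma 5.2.2 and the claim, $H^0(A_0\otimes J/I)=0$ as well. Thus $H^0(A\otimes J/I)=0$, and (5.2) forces $J=I$.

We now have $e(A\otimes I)>0$, whereas
$$e(A\otimes I^*)=\dim A_0\cdot e(I^*)+e(A_1\otimes I^*)\le0 .$$
Let $\eta$ be a cocharacter of $\mathrm{SO}(B)$ with weights $1,0,-1$ on $I$, $I^\perp/I$ and $B/I^\perp\cong I^*$. For $j=-1$ the left side of (5.1) is $e(A\otimes I)-e(A\otimes I^*)>0$. This contradiction completes the proof. ∎

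## 6. Examples

### 6.1. $\mathrm{SU}(3)$ in $\mathrm G_2$

We recompute the example of [BS, §5.4] by Theorem 3.1.1. Use coordinates $(\tilde x,\tilde y)$ and $(x,y)$ relative to the fundamental weights, the first simple root of $\mathrm G_2$ being short.

The only admissible cocharacter is $\chi=(1,0,-1)$. The Levi pair is a maximal torus in $\mathrm{GL}(2)$, whose root $\beta$ is short. So $(\mu',\mu'')\in\Delta_\chi$ if and only if
$$\mu'(\chi)+\mu''(\chi)=0,\qquad|\mu'(\beta^\vee)|\le|\mu''(\beta^\vee)|.$$

A datum is balanced when the two factors together contribute three roots that are negative on $\chi$. Up to exchanging $\tilde x$ and $\tilde y$, there are four cases.

| Roots from each factor | Condition (ii) | Regular solution |
|---|---|---|
| $3,0$ | $\tilde x+\tilde y=x+2y$, $\ \lvert\tilde x-\tilde y\rvert\le x$ | yes |
| $2,1$ | $\tilde x=x+y$, $\ \tilde x+2\tilde y\le x+3y$ | yes |
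| $1,2$ | $\tilde x+y=0$, $\ \tilde x+2\tilde y\le 2x+3y$ | no |
| $0,3$ | $\tilde x+\tilde y=y$, $\ \lvert\tilde x-\tilde y\rvert\le2x+3y$ | yes |

The facets off the walls are therefore given by
$$y\le\tilde x+\tilde y\le x+2y,\qquad\tilde x\le x+y,\qquad\tilde y\le x+y,$$
in agreement with [BS].

### 6.2. Horn's rule fails for general pairs

Let $\tilde G=\mathrm{SO}(3)\times\mathrm{SO}(3)\times\mathbb C^\times$. Let $\alpha_1,\alpha_2$ be its simple roots and $\epsilon$ the standard character of the last factor. Put
$$M=\mathbb C\oplus\mathbb C_{-\epsilon}\oplus(\mathbb C^3\otimes\mathbb C^3\otimes\mathbb C_\epsilon),\qquad G=\mathrm{GL}(M).$$
Define $\chi$ by $\alpha_1(\chi)=\alpha_2(\chi)=\epsilon(\chi)=1$.

The weights of $M_0$ are $0$, $\epsilon-\alpha_1$ and $\epsilon-\alpha_2$. The weights of $M_{<0}=M_{-1}$ are $-\epsilon$ and $\epsilon-\alpha_1-\alpha_2$. The pair is effective and $\chi$ is admissible.

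Order a weight basis of $M$ so that the trivial summand comes first and the other vectors follow in nondecreasing $\chi$-degree. Let $\mu_1,\dots,\mu_{11}$ be the corresponding weights of $T$. Let $R(w)$ consist of $\alpha_1$, $\alpha_2$ and the $\mu_k-\mu_i$ with $i<k$.

**6.2.1. Proposition.** *This datum satisfies (H), but its inequality (2.1) is false on $\Delta$.*

*Proof.* Exactly two roots of $R(w)$ are negative on $\chi$. Both have degree $-1$, and they restrict on $\tilde T$ to the weights of $M_{-1}$. Their sum restricts to $-\alpha_1-\alpha_2$, which is the sum of the roots of $\tilde{\mathfrak g}_{-1}$. So $\theta_{-1}$ vanishes on $\tilde{\mathfrak t}$, and hence lies in $\Delta_\chi$. All other $\theta_j$ are zero. Thus (H) holds.

Define $\lambda$ by $w^{-1}\lambda=(-\epsilon,-\mu_1)$. It is dominant, and $V_\lambda=\mathbb C_{-\epsilon}\otimes M^*$ has an invariant vector. So $\lambda\in\Delta$, while $\langle w^{-1}\lambda,\chi\rangle=-1$. ∎

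Theorem 3.2.1 rejects this datum. Take $\eta$ with $\alpha_1(\eta)=\alpha_2(\eta)=-1$ and $\epsilon(\eta)=1$, and take the open cell of $C$. The inequality in (b) then reads $1\le0$.

### 6.3. Schur $P$-functions

For a strict partition $\lambda$, let $D\lambda$ be the partition with Frobenius symbol $(\lambda_1,\lambda_2,\dots\mid\lambda_1-1,\lambda_2-1,\dots)$.

**6.3.1. Corollary.** *The function $P_\nu$ occurs in $P_\lambda P_\mu$ if and only if $s_{D\nu}$ occurs in $s_{D\lambda}s_{D\mu}$.*

*Proof.* Take $\tilde G=\mathrm{Sp}(2n)$ with $n$ large, $s=3$, and $S$ Lagrangian. By [P], $P_\nu$ occurs in $P_\lambda P_\mu$ exactly when the datum of $\lambda$, $\mu$ and the complement of $\nu$ is balanced and covering. Only the degree $-2$ occurs here, so by Section 4.3 this is equivalent to Levi-movability.

The roots of degree $-2$ belonging to $\lambda$ fill its shifted diagram, and their sum is $D\lambda$. The sum of all roots of degree $-2$ is the $n\times(n+1)$ rectangle. So (H) says that $s_{ND\nu}$ occurs in $s_{ND\lambda}s_{ND\mu}$ for some $N>0$. Now apply Theorem 3.3.1 and the saturation theorem of [KT], which allows us to take $N=1$. ∎

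## Appendix A. Filtered spaces

A *marked space* is a finite-dimensional vector space $U$ with subspaces $U^1,\dots,U^s$. Let $H^0(U)$ and $H^1(U)$ be the kernel and cokernel of $U\to\bigoplus_iU/U^i$, with dimensions $h^0$ and $h^1$. Put
$$e(U)=h^0(U)-h^1(U)=\dim U-\sum_i\operatorname{codim}U^i .$$
The space is *acyclic* if $h^0=h^1=0$. A *morphism* is a linear map that carries each marked subspace into the corresponding one. Subspaces and quotients inherit markings. The following facts are immediate.

**(A1)** A subspace and its quotient give a six-term exact sequence in cohomology. In particular $e$ is additive.

**(A2)** An injective morphism is injective on $H^0$, and a surjective morphism is surjective on $H^1$. A bijective morphism does not decrease $e$.

A *filtered space* carries $s$ decreasing filtrations indexed by the integers. The jumps of a filtration, with multiplicity, are its *weights*. We mark the space by the terms of index $0$, which have the weights $\ge0$. Subquotients, duals and tensor constructions inherit filtrations. The space $H^0(\operatorname{Hom}(U,U'))$ consists of the filtered maps.

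A single filtration and a flag of subspaces are split by a common basis. Hence tensor constructions commute with passage to the subquotients of a flag, and their Euler characteristics depend only on the weights. The weights of $\operatorname{Sym}^2U$ are those of $\Lambda^2U$ together with the doubled weights of $U$. Therefore:

**(A3)** $e(\operatorname{Sym}^2U)=e(\Lambda^2U)+e(U)$.

## References

[BVW] V. Baldoni, M. Vergne and M. Walter, *Horn inequalities and quivers*, arXiv:1804.00431.

[Be] P. Belkale, *Geometric proofs of Horn and saturation conjectures*, J. Algebraic Geom. 15 (2006).

[BK1] P. Belkale and S. Kumar, *Eigenvalue problem and a new product in cohomology of flag varieties*, Invent. Math. 166 (2006).

[BK2] P. Belkale and S. Kumar, *Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups*, J. Algebraic Geom. 19 (2010).

[BS] A. Berenstein and R. Sjamaar, *Coadjoint orbits, moment polytopes, and the Hilbert-Mumford criterion*, J. Amer. Math. Soc. 13 (2000).

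[Br] M. Brion, *On the general faces of the moment polytope*, Internat. Math. Res. Notices (1999).

[H] A. Horn, *Eigenvalues of sums of Hermitian matrices*, Pacific J. Math. 12 (1962).

[Kle] S. Kleiman, *The transversality of a general translate*, Compositio Math. 28 (1974).

[Kly] A. Klyachko, *Stable bundles, representation theory and Hermitian operators*, Selecta Math. 4 (1998).

[KT] A. Knutson and T. Tao, *The honeycomb model of $\mathrm{GL}_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).

[LMTW] E. Lerman, E. Meinrenken, S. Tolman and C. Woodward, *Nonabelian convexity by symplectic cuts*, Topology 37 (1998).

[P] P. Pragacz, *Algebro-geometric applications of Schur $S$- and $Q$-polynomials*, Lecture Notes in Math. 1478 (1991).

[PS] K. Purbhoo and F. Sottile, *The recursive nature of cominuscule Schubert calculus*, Adv. Math. 217 (2008).

[R1] N. Ressayre, *Geometric invariant theory and the generalized eigenvalue problem*, Invent. Math. 180 (2010).

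[R2] N. Ressayre, *A cohomology-free description of eigencones in types A, B, and C*, Internat. Math. Res. Notices (2012).

[RR] N. Ressayre and E. Richmond, *Branching Schubert calculus and the Belkale-Kumar product on cohomology*, Proc. Amer. Math. Soc. 139 (2011).

[Sc] A. Schofield, *General representations of quivers*, Proc. London Math. Soc. 65 (1992).

[VW] M. Vergne and M. Walter, *Inequalities for moment cones of finite-dimensional representations*, J. Symplectic Geom. 15 (2017).
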